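\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ann}{\mathbf{a}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{Tr}

\begin{document}

\title[Schatten norms of quantum Gaussian channels]{Gaussian optimizers for the Schatten norms of quantum Gaussian channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every multi-mode Gaussian channel, gauge-covariant or not, and for all $1\leq p,q\leq\infty$, the $\mathcal S^p\to\mathcal S^q$ norm is determined by Gaussian states and is multiplicative under tensor products. The proof extends to channels with several independent inputs. In particular, thermal states give the sharp constant in Young's inequality for the beam splitter for all exponents.
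\end{abstract}

\maketitle

\section{Introduction}

Loss, amplification and noise in optical links are described by bosonic Gaussian channels. How much such a channel must spread out its input is measured by its norm as a map from a Schatten space $\mathcal S^p$ to a Schatten space $\mathcal S^q$. Two conjectures about these norms have been open for a long time, the Gaussian optimizer conjecture and the multiplicativity conjecture; see \cite{DPTrGiAm} for a survey. In this paper we prove both, for all Gaussian channels and all exponents.

The first conjecture asserts that Gaussian states determine the norm. Its commutative model is Lieb's theorem on Gaussian kernels \cite{Li}. For $p=1$ it was proved for gauge-covariant and contravariant channels in \cite{MaGiHo,GiHoMa}, and recently for all Gaussian channels by Gao and Adesso \cite{GaAd}. For $p=q$ it was proved by Frank and Lieb \cite{FrLi} for gauge-covariant channels, and Holevo \cite{Ho2} removed the covariance assumption. In the range $1<p<q$ it was known only for special channels, notably the quantum limited one-mode attenuator and amplifier \cite{DPTrGi}. Our \emph{main result} (Theorem \ref{maingauss}) is that the conjecture holds with no restriction on the channel, the number of modes or the exponents.

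The second conjecture asserts that the norm of a tensor product of Gaussian channels is the product of the norms. This fails for general channels \cite{HaWi}. For Gaussian channels it was known for $p=1$ \cite{GiHoMa,GaAd} and for $p=q$ \cite{FrLi,Ho2}. We obtain it for all $p$ and $q$ (Corollary \ref{cormult}).

Both results follow from a theorem on channels with several independent inputs (Theorem \ref{mainmulti}). That theorem also settles, for all exponents, the conjecture \cite[Conj.~V.16]{DPTrGiAm} on Young's inequality for the beam splitter. The scale-invariant case of this conjecture was recently proved by Qiu and Xiong \cite{QiXi}. In the limit $p,q\to1$ we obtain sharp entropy bounds, among them the multi-mode constrained minimum output entropy inequality for amplifiers.

The main ingredient is an abstract operator inequality (Theorem \ref{mainabstract}). It implies that the tensor product of two maximizers satisfies the second order condition for a maximum \emph{strictly} in all directions that involve both factors. On the other hand, a beam splitter acting on the two factors is a symmetry of the problem and produces a flat direction. This direction must therefore vanish, and that forces the maximizers to be Gaussian.

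Several ideas in the proof come from earlier work. The rotation of two copies goes back to \cite{Li}. That local optimality tensorizes even when global optimality does not was discovered, for minimal output entropies (the case $p=1$), by Gour and Friedland \cite{GoFr} and Gour and Kemp \cite{GoKe}. The second variation at a regularized optimizer is used in OpenAI's preprint on the entropy photon-number inequality \cite{OA}, and in \cite{QiXi}, where the optimizer is mixed with explicit thermal states. The idea of deriving a new weighted inequality from known ones through parallel sums and Stieltjes functions is taken from \cite{OA}, which treats the weights belonging to the von Neumann entropy. What is new here is the tensorization inequality for Schatten weights. It requires neither a symmetry of the channel nor a candidate for the maximizer.


\section{An abstract tensorization bound}

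For $0<a<1$ we write $\bar a=1-a$ and
$$
w_a(t)=\frac{\sinh \bar a t}{\sinh at}\,,\qquad G_a(t,t')=\frac{w_a(t+t')}{w_a(t)\,w_a(t')}\,,\qquad t,t'\in\R\,.
$$
Removable singularities are always filled in by continuity. A self-adjoint operator is called \emph{diagonal} if it has an orthonormal basis of eigenvectors.

Fix $k\geq1$ and $a_0,\ldots,a_k\in(0,1)$. A \emph{system} consists of a separable Hilbert space $\mathfrak K=\bigoplus_{j=0}^k\mathfrak K_j$, a diagonal operator $t=\bigoplus t_j$, and a bounded self-adjoint operator $T=(T_{jl})$ with $T_{jj}=0$, such that for both signs
\begin{equation}\label{eq:system}
-\frac{e^{\pm t}}{w(t)}\leq T\leq 1
\end{equation}
on finite linear combinations of eigenvectors of $t$. Here and below, a function written without its index is taken with $a=a_j$ on the $j$-th summand. The system is \emph{strict} if $\langle\xi,(T+e^t/w(t))\xi\rangle>0$ for every non-zero such combination $\xi$.

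Given a second system $(\mathfrak K',t',T')$ with the same $a_j$, let $T\circ T'$ be the operator on $\bigoplus_j\mathfrak K_j\otimes\mathfrak K_j'$ with blocks $T_{jl}\otimes T_{jl}'$. On this space we write $t,t'$ for $t\otimes 1$ and $1\otimes t'$.

\begin{theorem}\label{mainabstract}
Assume that $a_j+a_l>1$ for all $j\neq l$. Then for any two systems
$$
T\circ T'\leq G(t,t')
$$
in the sense of forms. If the first system is strict, then $(T\circ T')\,\Xi=G(t,t')\,\Xi$ implies $\Xi=0$.
\end{theorem}

We shall deduce this from a statement about scalar functions. Put
$$
u_a(t)=\frac{w_a(t)}{w_a(t)+e^t}=e^{-at}\,\frac{\sinh\bar at}{\sinh t}\,,\qquad v_a(t)=u_a(-t)\,,\qquad \gamma_a=\frac1{1+G_a}\,.
$$
The function $u_a(t)=(e^{2\bar at}-1)/(e^{2t}-1)$ is strictly decreasing. Let
$$
P_a(t,t')=\big(u_a(t),v_a(t),u_a(t'),v_a(t')\big)\in(0,1)^4
$$
and let $m_a(t,t')$ be the arithmetic mean of these four numbers. The functions $\gamma_a$ and $m_a$ are invariant under $(t,t')\mapsto(-t,-t')$. Since $w_{\bar a}=1/w_a$,
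\begin{equation}\label{eq:duality}
u_a+v_{\bar a}=1\,,\qquad \gamma_a+\gamma_{\bar a}=1\,,\qquad m_a+m_{\bar a}=1\,.
\end{equation}
Moreover, $\gamma_a(t,t)=m_a(t,t)$; see \eqref{eq:secant} below.

We call $F:(0,\infty)^4\to(0,\infty)$ \emph{admissible} if it is non-decreasing in each variable, homogeneous of degree one, and has the following property. Let $A_1,\ldots,A_4$ be bounded, positive, injective operators which are diagonal in a common basis, let $B_1,\ldots,B_4$ be such operators on a second Hilbert space, and let $W$ be bounded. Then
$$
W^*A_iW\leq B_i\ \ (i=1,\ldots,4)\qquad\text{implies}\qquad W^*F(A)W\leq F(B)\,.
$$

\begin{lemma}\label{separate}
Let $0<b<a_*<1$ and $a_*>1/2$. There is an admissible $\Gamma$ with $\Gamma(1,1,1,1)=1$ such that
\begin{enumerate}
\item $\Gamma(P_a)\geq\gamma_a$ for all $a\in[a_*,1)$, with equality only where $t=t'$;
\item $\Gamma(P_b)\leq\gamma_b$, with equality only where $\gamma_b=m_b$.
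\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{mainabstract}]
We may assume that $a_0$ is the smallest of the $a_j$. Then Lemma \ref{separate} applies with $b=\bar a_0$ and $a_*=\min_{j\geq1}a_j$.

\emph{The inequality.} Let $V=(1-T)^{1/2}$ and let $V_j:\mathfrak K_j\to\mathfrak K$ be its restrictions. They are isometries, and $V_j^*V_l=-T_{jl}$ for $j\neq l$. The lower bounds in \eqref{eq:system} say that $Vu(t)^{1/2}$ and $Vv(t)^{1/2}$ are contractions, that is,
\begin{equation}\label{eq:povm}
\sum_{j=0}^kV_j\,u(t_j)\,V_j^*\leq1\,,\qquad \sum_{j=0}^kV_j\,v(t_j)\,V_j^*\leq 1\,.
\end{equation}
Define $V_j'$ in the same way and set $W_j=V_j\otimes V_j'$. The operator with blocks $W_j^*W_l$ is $1+T\circ T'$. Hence, with $\gamma_j=\gamma_{a_j}(t_j,t_j')$, the claimed inequality is equivalent to $\sum_jW_j\gamma_jW_j^*\leq1$.

Let $u^\sharp=1-V_0u(t_0)V_0^*$ and $v^\sharp=1-V_0v(t_0)V_0^*$. By \eqref{eq:duality}, these operators act as $u_b(-t_0)$ and $v_b(-t_0)$ on the range of $V_0$, and as $1$ on its orthogonal complement. Since $V_j'V_j'^*\leq1$, \eqref{eq:povm} gives
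$$
\sum_{j\geq1}W_j\,u(t_j)\,W_j^*\leq u^\sharp\otimes1\,.
$$
The analogous bounds hold for $v(t_j)$, $u(t_j')$ and $v(t_j')$. As $\Gamma$ is admissible and at most $1$ on $(0,1]^4$,
$$
\sum_{j\geq1}W_j\,\Gamma\big(P_{a_j}(t_j,t_j')\big)W_j^*\leq W_0\,\Gamma\big(P_b(-t_0,-t_0')\big)W_0^*+1-W_0W_0^*\,.
$$
Using $1-\gamma_0=\gamma_b(-t_0,-t_0')$ we arrive at
\begin{align}
1-\sum_{j\geq0}W_j\gamma_jW_j^*&\geq W_0\,\big[\gamma_b-\Gamma(P_b)\big](-t_0,-t_0')\,W_0^*\notag\\
&\quad+\sum_{j\geq1}W_j\,\big[\Gamma(P_{a_j})-\gamma_{a_j}\big](t_j,t_j')\,W_j^*\,.\label{eq:remainder}
\end{align}
By Lemma \ref{separate} every term on the right is non-negative.

\emph{The case of equality.} Suppose that $(T\circ T')\Xi=G\,\Xi$ with $\Xi\neq0$. Put $\Psi=\sum_jW_j\Xi_j$ and $\psi_j=W_j^*\Psi=\gamma_j^{-1}\Xi_j$. Then $\Psi\neq0$ and $\sum_jW_j\gamma_jW_j^*\Psi=\Psi$. By \eqref{eq:remainder} and Lemma \ref{separate}, $\psi_j\in\ker(t_j-t_j')$ for $j\geq1$, and $\gamma_j\psi_j=m(t_j,t_j')\psi_j$ for all $j\geq0$. Thus
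$$
\sum_j\langle\psi_j,m(t_j,t_j')\psi_j\rangle=\|\Psi\|^2\,.
$$
The left side is the average of four terms. With $B_j=V_ju(t_j)V_j^*$ and $\Pi_j=V_jV_j^*$, and primed analogues, the first of them is
$$
\sum_j\langle\Psi,(B_j\otimes\Pi_j')\Psi\rangle\leq\sum_j\langle\Psi,(B_j\otimes1)\Psi\rangle\leq\|\Psi\|^2\,,
$$
and the other three obey similar bounds. So equality holds throughout. Since $u>0$, this means that
$$
\sum_j(B_j\otimes1)\Psi=\Psi\,,\qquad (\Pi_j\otimes1)\Psi=(\Pi_j\otimes\Pi_j')\Psi=(1\otimes\Pi_j')\Psi\,.
$$
For $j\geq1$ it follows that
$$
(B_j\otimes1)\Psi=W_j\,u(t_j)\psi_j=W_j\,u(t_j')\psi_j=(1\otimes B_j')\Psi\,.
$$
Therefore $B_1,\ldots,B_k$ commute with the trace class operator $\tr_{\mathfrak K'}|\Psi\rangle\langle\Psi|$.

Let $\mathfrak F$ be an eigenspace of this operator for a positive eigenvalue. It is finite dimensional and invariant under $B_1,\ldots,B_k$. As $\sum_jB_j=1$ on $\mathfrak F$, it is also invariant under $B_0$. Hence $V_j^*\mathfrak F$ is invariant under $u(t_j)$, and since $u$ is injective, it is spanned by finitely many eigenvectors of $t_j$. Take $0\neq f\in\mathfrak F$ and put $\xi=u(t)Vf$, which is a finite combination of eigenvectors of $t$. Then $V\xi=\sum_jB_jf=f$, so $\xi\neq0$ and $(1-T)\xi=Vf=u(t)^{-1}\xi$. This says that $(T+e^t/w(t))\xi=0$, so the first system is not strict.
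\end{proof}

It remains to prove Lemma \ref{separate}. We begin with two general facts. By L\"owner's theorem \cite[Ch.~V]{Bh}, a function $f:(0,\infty)\to(0,\infty)$ is operator monotone if and only if it continues analytically to $\C\setminus(-\infty,0]$ with $\im f\geq0$ in the upper half-plane. This is also equivalent to a representation
$$
f(x)=c_0+c_1x+\int_{(0,\infty)}\frac{x}{x+r}\,d\nu(r)\,,\qquad c_0,c_1\geq0\,,\quad\nu\geq0\,.
$$
Such functions are preserved by composition, harmonic means and positive pointwise limits.

Next, for $A,B>0$ and $Y\geq0$ let
\begin{align*}
M(A,B,Y)&=\frac{A+B}2-\frac{(A-B)^2}{2(A+B+2Y)}\\
&=\frac12\min_{\eta\in\C}\left(A|1+\eta|^2+B|1-\eta|^2+2Y|\eta|^2\right).
\end{align*}
The coordinate functions are admissible. So are positive linear combinations of admissible functions and, by dominated convergence, their positive pointwise limits. If $F_1,F_2$ are admissible and $F_3$ is admissible or zero, then $M(F_1,F_2,F_3)$ is admissible. Indeed, the quadratic form of $M$ at a vector $\psi$ is a minimum over vectors $\eta$ as above, and if $\eta$ is optimal for $\psi$, then $W\eta$ is a trial vector for $W\psi$. For $F_3=0$ we get harmonic means. The integral representation then shows, as in \cite{KuAn}, that
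\begin{equation}\label{eq:perspective}
F_2\,f(F_1/F_2)\ \text{ is admissible whenever $f$ is operator monotone.}
\end{equation}

We now express $\gamma_a$ through $M$. Abbreviate $u=u_a(t)$, $v=v_a(t)$ and
$$
\sigma=u+v=1-\frac{\sinh(2a-1)t}{\sinh t}\,,\qquad z=uv=\frac{\sinh^2\bar at}{\sinh^2t}\,,\qquad \delta=\frac{v-u}2\,.
$$
Primes indicate the same quantities at $t'$. We have $\sigma/(2\delta)=\coth at$ and $1/\delta=\coth at+\coth\bar at$, so $\delta$ is strictly increasing in $t$. Also,
$$
G_a(t,t')=\frac{\coth\bar at+\coth\bar at'}{\coth at+\coth at'}\,.
$$
Consequently,
\begin{equation}\label{eq:secant}
\gamma_a=\frac{\sigma\delta'+\sigma'\delta}{2(\delta+\delta')}=m_a-\frac{(\sigma-\sigma')(\delta-\delta')}{4(\delta+\delta')}\,.
\end{equation}
For $a=1/2$ this gives $\gamma_a=m_a$. For $a>1/2$ we insert $4\delta^2=\sigma^2-4z$ and obtain
\begin{equation}\label{eq:network}
\gamma_a=M\Big(\frac{u+v'}2,\frac{v+u'}2,y\Big)\,,\qquad y=-\frac{z-z'}{\sigma-\sigma'}\,.
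\end{equation}
The first two arguments differ by $\delta-\delta'$, so they coincide only for $t=t'$. The next two lemmas describe $y$ and show in particular that it is positive and finite.

\begin{lemma}\label{pick}
Let $1/2<a<1$. There is an increasing function $\phi_a$ on $(0,\infty)$ with $\phi_a(0+)=0$ such that $\phi_a(z)=1-\sigma$ for all $t\in\R$ and $1/\phi_a'$ is operator monotone. Moreover, the solution $z=z_a(h)$ of $z/h+\phi_a(z)=1$ is an operator monotone function of $h>0$.
\end{lemma}

\begin{proof}
For $0<c<1$ let
$$
L_c(t)=\ln\frac{\sinh t}{\sinh ct}=\ln\frac1c+\sum_{n\geq1}\ln\frac{1+t^2/(n\pi)^2}{1+c^2t^2/(n\pi)^2}\,.
$$
This is a real analytic function of $t^2\in(-\pi^2,\infty)$ with positive derivative and range $\R$. So $z=e^{-2L_{\bar a}}$ and $\phi=e^{-L_{2a-1}}$ define an analytic function $\phi=\phi_a(z)$ on $(0,\infty)$ with $\phi'>0$ and $\phi(0+)=0$. We also put $\zeta=e^{-2L_a}$ and note that $\zeta=z+\phi$.

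\emph{Analytic continuation.} Let $S=\{t=\xi+i\tau:\xi>0,\ 0<\tau<\pi\}$. For $t\in S$,
$$
\re\,(c\coth ct)=\sum_{n\in\mathbb Z}\frac{\xi}{\xi^2+(\tau-n\pi/c)^2}
$$
is strictly increasing in $c\in(0,1]$. Since $L_c'=\coth t-c\coth ct$, we get the first of the following inequalities, and the second follows by integration in $\tau$:
\begin{equation}\label{eq:args}
0<\re L_a'<\re L_{\bar a}'\,,\qquad 0<\im L_a<\im L_{\bar a}\qquad\text{in }S\,.
\end{equation}
As $S$ is convex and $\re L_{\bar a}'>0$, the function $L_{\bar a}$ is injective on $S$. It is real on the lower and left edges of $S$. On the upper edge $\im L_{\bar a}=\pi-\arg\sinh\bar at>\pi/2$, because $\bar a<1/2$. As $t\to i\pi$ or $t\to\infty$ we have $|\re L_{\bar a}|\to\infty$. Therefore the intersection of $L_{\bar a}(S)$ with the strip $\{0<\im\leq\pi/2\}$ is non-empty, relatively open and relatively closed, and hence is the whole strip.

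Thus $t\in S$ is an analytic function of $z$ in the lower half-plane, up to and including the negative half-line. This continues $\phi$ and $\zeta$ to the lower half-plane and, by reflection, to $\C\setminus(-\infty,0]$.

\emph{The sign of $\im\phi'$.} We have
$$
\frac{d\zeta}{dz}=\frac\zeta z\,\frac{L_a'}{L_{\bar a}'}=\frac\zeta z\,\frac{\bar a(1-\zeta)-(1+a)z}{a(1-z)-(1+\bar a)\zeta}\,.
$$
The second expression follows from the addition theorems, which give
$$
2\delta\coth t=1-\zeta-z\,,\qquad 2\delta\coth at=1-\zeta+z\,,\qquad 2\delta\coth\bar at=1+\zeta-z
$$
with $\delta=\sinh at\,\sinh\bar at/\sinh t$. By the first expression and \eqref{eq:args},
$$
\arg\frac{d\zeta}{dz}=2\im(L_{\bar a}-L_a)+\arg L_a'-\arg L_{\bar a}'
$$
is harmonic in the lower half-plane and takes values in $(-\pi,2\pi)$ there and on the negative half-line. It vanishes on the positive half-line.

At $z=-r<0$ we have $\im\zeta<0$ by \eqref{eq:args}, and the second expression reads
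$$
\frac{d\zeta}{dz}=-\frac{\bar a}{(1+\bar a)r}\Big(\zeta+(\zeta_1-\zeta_0)\frac{\zeta}{\zeta_0-\zeta}\Big)\,,
$$
where $\zeta_0=a(1+r)/(1+\bar a)$ and $\zeta_1=1+(1+a)r/\bar a$. Since $0<\zeta_0<\zeta_1$, this has positive imaginary part. So $\arg(d\zeta/dz)\in(0,\pi)$ on the negative half-line. The maximum principle for bounded harmonic functions now gives $\im\phi'=\im(d\zeta/dz)>0$ in the lower half-plane. Hence $1/\phi'$ is operator monotone.

\emph{The function $z_a$.} It follows that $\chi(z)=z/\phi(z)=(\int_0^1\phi'(\theta z)\,d\theta)^{-1}$ is operator monotone. The equation for $z_a(h)$ has a unique solution and can be written as $1/z=1/h+1/\chi(z)$. The iterates $z^{(0)}=h$, $1/z^{(n+1)}=1/h+1/\chi(z^{(n)})$ are operator monotone functions of $h$. They decrease in $n$ and stay above $z_a(h)$, so they converge to $z_a(h)$.
\end{proof}

For $1/2<a<1$ and $h,h'>0$ define $y_a(h,h')$ by
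\begin{equation}\label{eq:defy}
\frac1{y_a(h,h')}=\bar a\int_0^1\phi_a'\big(\theta z_a(\bar ah)+(1-\theta)z_a(\bar ah')\big)\,d\theta\,.
\end{equation}
Since $z=z_a(z/\sigma)$, the quantity $y$ in \eqref{eq:network} is
\begin{equation}\label{eq:ycurve}
y=\bar a\,y_a\Big(\frac{z}{\bar a\sigma},\frac{z'}{\bar a\sigma'}\Big)\,.
\end{equation}
With $x=a|t|$, $\eta=\bar a|t|$ and $\ell(x)=x^{-1}\sinh x$ we have
\begin{equation}\label{eq:param}
\sqrt z=\bar a\,\frac{\ell(\eta)}{\ell(x+\eta)}\,,\qquad \frac z{\bar a\sigma}=\frac{\ell(\eta)}{2\,\ell(x+\eta)\cosh x}\,.
\end{equation}
The last quantity runs through $(0,1/2]$ as $t$ varies. The function $\ell(x)=\frac12\int_{-1}^1e^{\theta x}d\theta$ is log-convex, so $\ell(\eta)/\ell(x+\eta)$ is non-increasing in $\eta$.

\begin{lemma}\label{monotone}
For $0<h,h'\leq1/2$, the number $y_a(h,h')$ is strictly decreasing in $a\in(1/2,1)$.
\end{lemma}

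\begin{proof}
\emph{The case $h=h'$.} Let $h=z/(\bar a\sigma)$ be given by \eqref{eq:param} with $x>0$, and put $U(x)=x\coth x$. From $\phi'=\phi L_{2a-1}'/(2zL_{\bar a}')$ and $tL_c'(t)=U(t)-U(ct)$ we find
$$
y_a(h,h)=\frac{2(x+\eta)\,\ell(\eta)^2}{\sinh^2x-\sinh^2\eta}\cdot\big(U(x+\eta)-U(\eta)\big)\cdot\frac{\eta}{U(x+\eta)-U(x-\eta)}\,.
$$
Fix $x$ and let $\eta\in(0,x)$ increase. The first factor increases strictly. The second one increases because $U''(x)=2(U(x)-1)/\sinh^2x>0$. The third one increases because $U'$ is concave on $(0,\infty)$. Indeed, $U'''(x)\leq0$ is equivalent to $3\sinh2x\leq2x(2+\cosh2x)$, which is seen by comparing Taylor coefficients.

Now replace $a$ by $c\in(1/2,a)$ and keep $x$ fixed. Then $\eta=(1/a-1)x$ increases, and $h$ is replaced by some $\tilde h\leq h$. Since $y_c$ is non-decreasing in its arguments, $y_a(h,h)<y_c(\tilde h,\tilde h)\leq y_c(h,h)$. The endpoint $h=1/2$ corresponds to $x\to0$, where the formula gives $y_a=(2-a)/(4a-2)$. This is strictly decreasing too.

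\emph{The case $h<h'$.} Let $\sigma(h)=1-\phi_a(z_a(\bar ah))=z_a(\bar ah)/(\bar ah)$. The definition of $y_a$ says that
$$
\sigma(h)\big(h+y_a(h,h')\big)=\sigma(h')\big(h'+y_a(h,h')\big)\,.
$$
Letting $h'\to h$ gives $-(\ln\sigma)'(h)=1/(h+y_a(h,h))$. Hence
$$
\int_h^{h'}\frac{dr}{r+y_a(h,h')}=\ln\frac{\sigma(h)}{\sigma(h')}=\int_h^{h'}\frac{dr}{r+y_a(r,r)}\,,
$$
and the assertion follows from the first case.
\end{proof}

\begin{proof}[Proof of Lemma \ref{separate}]
If $b\leq1/2$, we take for $\Gamma$ the arithmetic mean. Then (1) follows from \eqref{eq:network}, and (2) from $\gamma_b-m_b=m_{\bar b}-\gamma_{\bar b}\geq0$.

If $b>1/2$, we choose $c\in(b,a_*)$ and put $p=1/c\in(1,2)$. For independent variables $(u,v,u',v')\in(0,\infty)^4$ let
$$
h=\frac{uv}{u+v}\,,\qquad h'=\frac{u'v'}{u'+v'}\,,\qquad \lambda=\bar c\,\frac{u^p-v^p}{u^{p-1}-v^{p-1}}\,,\qquad Y=\lambda\,y_c\Big(\frac h\lambda,\frac{h'}\lambda\Big)\,,
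$$
and
$$
\Gamma=M\Big(\frac{u+v'}2,\frac{v+u'}2,Y\Big)\,.
$$
The functions $h,h'$ are admissible. So is $\lambda$, by \eqref{eq:perspective}, since
$$
\frac{x^p-1}{x^{p-1}-1}=x+\Big(\frac{\sin\pi(p-1)}\pi\int_0^\infty\frac{r^{p-1}\,dr}{(1+r)(x+r)}\Big)^{-1}
$$
is operator monotone. By Lemma \ref{pick} and \eqref{eq:perspective}, the functions
$$
Z_\theta=\theta\lambda\,z_c(\bar ch/\lambda)+(1-\theta)\lambda\,z_c(\bar ch'/\lambda)\qquad\text{and}\qquad Y_\theta=\frac{\lambda}{\bar c\,\phi_c'(Z_\theta/\lambda)}
$$
are admissible. By \eqref{eq:defy}, $1/Y=\int_0^1Y_\theta^{-1}d\theta$, so $Y$ is a limit of harmonic means of the $Y_\theta$. Thus $Y$ and $\Gamma$ are admissible, and clearly $\Gamma(1,1,1,1)=1$. These formulas also show that $\lambda\,y_c(h/\lambda,h'/\lambda)$ is non-decreasing in $\lambda$ for fixed $h,h'$.

At the point $P_a(t,t')$ we have, with $x=a|t|$,
$$
\lambda=\sqrt z\ \frac{\ell(x+\eta_c)}{\ell(\eta_c)}\,,\qquad \eta_c=(1/c-1)x\,.
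$$
By \eqref{eq:param}, $\lambda\geq\bar a$ if $a>c$ and $\lambda\leq\bar a$ if $a<c$. For $a>c$, Lemma \ref{monotone} and \eqref{eq:ycurve} now give
$$
Y\geq\bar a\,y_c(h/\bar a,h'/\bar a)>\bar a\,y_a(h/\bar a,h'/\bar a)=y\,.
$$
For $a=b$ both inequalities are reversed. Since $M(A,B,Y)$ is strictly increasing in $Y$ unless $A=B$, the lemma follows from \eqref{eq:network}.
\end{proof}


\section{Application to general Gaussian channels}

On the Fock space over $\C^s$, $s\geq1$, let $\ann_1,\ldots,\ann_s$ be the annihilation operators, $N=\sum\ann_i^*\ann_i$ the number operator and $D(z)=\exp\sum(z_i\ann_i^*-\bar z_i\ann_i)$ the Weyl operators. We write $\|\cdot\|_p$ for the Schatten norms and $p'$ for the dual exponent.

A state $\omega$ is \emph{Gaussian} if $\tr\omega D(z)=e^{il(z)-Q(z)}$ with a real linear form $l$ and a real quadratic form $Q$ on $\C^s\cong\R^{2s}$. It is \emph{centered} if $l=0$. The one-mode thermal state $\omega_E$, $E\geq0$, has $l=0$, $Q(z)=(E+\frac12)|z|^2$ and
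\begin{equation}\label{eq:thermal}
\|\omega_E\|_p=\big((E+1)^p-E^p\big)^{-1/p}\,.
\end{equation}
We use the following standard facts (see, e.g., \cite[Ch.~12]{Ho}).
\begin{itemize}
\item A Gaussian state is unitarily equivalent to $\omega_{E_1}\otimes\cdots\otimes\omega_{E_s}$, where $\prod(E_i+\frac12)^2=\det Q$. It satisfies $\tr\omega e^{\delta N}<\infty$ for some $\delta>0$.
\item Adding $\delta|z|^2$ to $Q$ produces a faithful (that is, injective) Gaussian state, which tends to $\omega$ in $\mathcal S^1$ as $\delta\to0$.
\item Transposition in the number basis preserves multiples of centered Gaussian states. So does $\omega\mapsto e^{-\epsilon N}\omega e^{-\epsilon N}$, also if $N$ counts only some of the modes.
\end{itemize}

A \emph{Gaussian channel} from $s$ to $s'$ modes is a completely positive, trace preserving map $\Phi$ with
$$
\Phi^*(D(z))=e^{-\mu(z)}D(Kz)\,,\qquad z\in\C^{s'}\,,
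$$
where $K:\C^{s'}\to\C^s$ is real-linear and $\mu\geq0$ is a real quadratic form. An additional displacement would not affect any norm. The channel is \emph{gauge-covariant} if $K$ is complex-linear and $\mu(z)=z^*\mu z$ with a Hermitian matrix $\mu$. We set
$$
\|\Phi\|_{\mathcal S^p\to\mathcal S^q}=\sup_{0\neq X\in\mathcal S^1}\frac{\|\Phi(X)\|_q}{\|X\|_p}\in(0,\infty]\,.
$$

\begin{theorem}\label{maingauss}
Let $\Phi$ be a Gaussian channel and $1\leq p,q\leq\infty$. Then
$$
\|\Phi\|_{\mathcal S^p\to\mathcal S^q}=\sup_{\omega\ \mathrm{Gaussian}}\frac{\|\Phi(\omega)\|_q}{\|\omega\|_p}\,.
$$
\end{theorem}

For $q<p$ both sides are infinite by Proposition \ref{bounded} below. For $p\leq q$ the theorem is the case $k=1$ of the next one.

Let the input space be a product $\mathfrak H_1\otimes\cdots\otimes\mathfrak H_k$ of Fock spaces and let $\mathfrak H_0$ be the output space. A \emph{symmetry} of $\Phi$ is a tuple $(U_0,\ldots,U_k)$, where each $U_j$ is the second quantization on $\mathfrak H_j$ of a unitary matrix, such that $\Phi(UXU^*)=U_0\Phi(X)U_0^*$ for $U=U_1\otimes\cdots\otimes U_k$ and all $X$.

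\begin{theorem}\label{mainmulti}
Let $\Phi$ be a Gaussian channel. Let $1\leq p_1,\ldots,p_k\leq q\leq\infty$ satisfy $1/p_j+1/p_l\geq1$ for $j\neq l$. Then
$$
\sup_{0\neq X_j\in\mathcal S^1}\frac{\|\Phi(X_1\otimes\cdots\otimes X_k)\|_q}{\|X_1\|_{p_1}\cdots\|X_k\|_{p_k}}=\sup_{\omega_j}\frac{\|\Phi(\omega_1\otimes\cdots\otimes\omega_k)\|_q}{\|\omega_1\|_{p_1}\cdots\|\omega_k\|_{p_k}}\,,
$$
where $\omega_j$ runs through the centered Gaussian states that commute with $U_j$ for every symmetry of $\Phi$.
\end{theorem}

We draw some consequences before turning to the proof.

\begin{corollary}\label{cormult}
For Gaussian channels $\Phi_1,\ldots,\Phi_M$ and $1\leq p,q\leq\infty$,
$$
\|\Phi_1\otimes\cdots\otimes\Phi_M\|_{\mathcal S^p\to\mathcal S^q}=\|\Phi_1\|_{\mathcal S^p\to\mathcal S^q}\cdots\|\Phi_M\|_{\mathcal S^p\to\mathcal S^q}\,.
$$
\end{corollary}

Product inputs show that the left side is at least the right side. For the converse we may assume $p\leq q$, and we apply Theorem \ref{mainmulti} with $k=1$. The parity $(-1)^N$ of any single factor is a symmetry. A Gaussian state that commutes with all these parities has a block diagonal $Q$, so it is a product state.

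\begin{corollary}\label{corgauge}
If $\Phi$ is gauge-covariant and $1\leq p\leq q<\infty$, then
$$
\|\Phi\|_{\mathcal S^p\to\mathcal S^q}=\sup_{E\geq0}\frac{\big(\det((E+1)^p-E^p)\big)^{1/p}}{\big(\det((F+1)^q-F^q)\big)^{1/q}}\,,
$$
where $E$ runs through the non-negative $s\times s$ matrices and $F=K^*(E+\frac12)K+\mu-\frac12$.
\end{corollary}

Indeed, the $e^{i\theta N}$ are symmetries. The invariant Gaussian states are those with $Q(z)=z^*(E+\frac12)z$, and their norms follow from \eqref{eq:thermal}. The norm found in \cite{FrLi} for $p=q$ is the limit of this quotient as $E\to\infty$.

\begin{corollary}\label{coryoung}
Let $0<\eta<1$ and let $\mathcal B$ be the $s$-mode beam splitter, given by $\mathcal B^*(D(z))=D(\sqrt\eta\,z)\otimes D(\sqrt{1-\eta}\,z)$. For all $1\leq p_1,p_2,q\leq\infty$,
$$
\sup_{0\neq X_1,X_2\in\mathcal S^1}\frac{\|\mathcal B(X_1\otimes X_2)\|_q}{\|X_1\|_{p_1}\|X_2\|_{p_2}}=\sup_{E_1,E_2\geq0}\left(\frac{\|\omega_{\eta E_1+(1-\eta)E_2}\|_q}{\|\omega_{E_1}\|_{p_1}\|\omega_{E_2}\|_{p_2}}\right)^s.
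$$
\end{corollary}

If $1/p_1+1/p_2\geq1+1/q$, then Theorem \ref{mainmulti} applies. Every unitary $s\times s$ matrix gives a symmetry, so only the states $\omega_E^{\otimes s}$ remain. Otherwise both sides are infinite, as one sees by letting $E_1=E_2\to\infty$. The case $1/p_1+1/p_2=1+1/q$, with the explicit value of the constant, is the theorem of \cite{QiXi}.

The last corollary concerns the entropy $S(\rho)=-\tr\rho\ln\rho$. We write $g(E)=S(\omega_E)$.

\begin{corollary}\label{corent}
Let $\Phi$ be a Gaussian channel and $0\leq\lambda\leq1$. Then every state $\rho$ of finite entropy satisfies
$$
S(\Phi(\rho))-\lambda S(\rho)\geq\inf_{\omega\ \mathrm{Gaussian}}\big(S(\Phi(\omega))-\lambda S(\omega)\big)\,.
$$
If $\Phi$ is a gauge-covariant one-mode channel with $\Phi(\omega_E)=\omega_{\kappa E+n}$, $\kappa>0$, and $\rho$ is an $s$-mode state of finite entropy, then
$$
S(\Phi^{\otimes s}(\rho))\geq s\,g\big(\kappa\,g^{-1}(S(\rho)/s)+n\big)\,.
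$$
\end{corollary}

The case $\lambda=0$ of the first bound is in \cite{GaAd}. The second bound was known for $s=1$ \cite{DPTrGi2} and, at finite energy, for attenuators \cite{OA} and additive noise \cite{BeMe}. Amplifiers are left open in \cite{BeMe}.

\begin{proof}
Let $S_q(\rho)=-q'\ln\|\rho\|_q\leq S(\rho)$. For $q>1$ and $1/p'=\lambda/q'$, Theorem \ref{maingauss} gives
$$
S(\Phi(\rho))-\lambda S_p(\rho)\geq\inf_\omega\big(S_q(\Phi(\omega))-\lambda S(\omega)\big)\,.
$$
For $\omega_E\propto e^{-\beta N}$ the second derivative of $\ln\tr\omega_E^q$ with respect to $q$ is $\beta^2/(4\sinh^2(q\beta/2))\leq1$. Hence $S-S_q\leq s'(q-1)/2$ on all Gaussian states of $s'$ modes. The first bound follows as $q\to1$.

For $\Phi^{\otimes s}$, Theorem \ref{mainmulti} allows us to restrict the infimum to the states $\omega_E^{\otimes s}$. It then suffices to show that $f=g(\kappa g^{-1}(\cdot)+n)$ is convex with $0\leq f'\leq1$, for we can choose $\lambda=f'(S(\rho)/s)$. With the logarithmic mean $L(x,y)=(x-y)/\ln(x/y)$,
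$$
f'(g(E))=\frac{L(E,E+1)}{L(E+n/\kappa,E+(n+1)/\kappa)}\,.
$$
Complete positivity gives $n/\kappa\geq0$ and $(n+1)/\kappa\geq1$. The claim follows since $L$ is increasing in both arguments and $\partial_E\ln L(E+x,E+y)=L(1/(E+x),1/(E+y))$.
\end{proof}

Theorem \ref{mainmulti} will be obtained by approximation from a non-degenerate problem, in which inputs and output play the same role.

\begin{proposition}\label{nondeg}
Let $C$ be a faithful, centered Gaussian state on $\mathfrak H_0\otimes\cdots\otimes\mathfrak H_k$, $k\geq1$. Let $1<p_0,\ldots,p_k<\infty$ satisfy $1/p_j+1/p_l>1$ for $j\neq l$. Then
$$
\Lambda(X_0,\ldots,X_k)=\tr C\,(X_0\otimes\cdots\otimes X_k)
$$
has exactly one maximizer among all $X_j\geq0$ with $\|X_j\|_{p_j}=1$. Its components are multiples of centered Gaussian states.
\end{proposition}

\begin{proof}
\emph{Step 1. Existence and decay.} A maximizing sequence has a subsequence whose components converge weakly in $\mathcal S^{p_j}$. The tensor products are bounded and converge in the weak operator topology, and $C$ is trace class. So the limit is a maximizer. We multiply $C$ by a constant so that the maximum is $1$.

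Let $(X_j)$ be any maximizer. The case of equality in H\"older's inequality gives
\begin{equation}\label{eq:el}
X_j^{p_j-1}=\tr_{\neq j}\Big(C\bigotimes_{l\neq j}X_l\Big)\,,
\end{equation}
where the trace is over all factors except the $j$-th. Since $C$ is faithful, $X_j$ is injective. Since $X_l\leq1$, we have $X_j^{p_j-1}\leq\tr_{\neq j}C$, and the right side is a multiple of a Gaussian state.

Dropping the index $j$, let $x_n>0$ and $\psi_n$ be the eigenvalues and eigenvectors of $X$, and put $N_n=\langle\psi_n,N\psi_n\rangle$. By Jensen's inequality there are constants $\delta,c>0$ with
$$
x_n^{p-1}e^{\delta N_n}\leq x_n^{p-1}\langle\psi_n,e^{\delta N}\psi_n\rangle\leq c\,,
$$
and $\sum_ne^{-\epsilon N_n}\leq\tr e^{-\epsilon N}<\infty$ for all $\epsilon>0$. Therefore
\begin{equation}\label{eq:decay}
\sum_nx_n^r(1+N_n)<\infty\qquad\text{for all }r>0\,.
\end{equation}
In particular, $\ann_iX^r$ and $\ann_i^*X^r$ are trace class for all $r>0$.

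\emph{Step 2. A maximizer defines a system.} Let $a_j=1/p_j$. Still dropping $j$, we consider matrices $H=(H_{nm})$ in the basis $(\psi_n)$ and put $t_{nm}=\frac p2\ln(x_n/x_m)$. Let $\mathfrak K_j$ be the Hilbert space of those $H$ for which
$$
\|H\|^2=\sum_{n,m}\frac{x_n^{p-1}-x_m^{p-1}}{x_n-x_m}\,|H_{nm}|^2=\sum_{n,m}(x_nx_m)^{p/2-1}\,w_a(t_{nm})\,|H_{nm}|^2
$$
is finite and $\sum_nx_n^{p-1}H_{nn}=0$. Let $t_j$ multiply $H_{nm}$ by $t_{nm}$. This is a diagonal operator, and finite matrices (those with finitely many non-zero entries) are dense in each of its eigenspaces.

For $j\neq l$ let $\Lambda_{jl}(H,\tilde H)$ be the value of $\Lambda$ when $X_j$ is replaced by $H$ and $X_l$ by $\tilde H$. For finite matrices we define
\begin{equation}\label{eq:defT}
\langle H,T_{jl}\tilde H\rangle=\Lambda_{jl}(H^*,\tilde H)\,,\qquad T_{jj}=0\,.
\end{equation}
Let $\xi=(H_j)$ consist of finite self-adjoint matrices $H_j\in\mathfrak K_j$. For small $\epsilon$ we have $X_j+\epsilon H_j\geq0$. The second derivative formula for a trace function of a finite matrix and \eqref{eq:el} give
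\begin{align*}
\|X_j+\epsilon H_j\|_{p_j}&=1+\tfrac12\epsilon^2\|H_j\|^2+O(\epsilon^3)\,,\\
\Lambda\big((X_j+\epsilon H_j)_j\big)&=1+\tfrac12\epsilon^2\langle\xi,T\xi\rangle+O(\epsilon^3)\,.
\end{align*}
By maximality, $\langle\xi,T\xi\rangle\leq\|\xi\|^2$. Both forms are real and symmetric on self-adjoint matrices, so this extends to all finite matrices. Taking only two non-zero components and varying a phase gives $\|T_{jl}\|\leq1$. Thus $T$ is bounded and self-adjoint, and $T\leq1$.

For the lower bounds let $\Omega=(\bigotimes X_j^{1/2})\,C\,(\bigotimes X_j^{1/2})$. This is a faithful state, and by \eqref{eq:el} its marginals are $X_j^{p_j}$. For finite matrices put $A_j=X_j^{-1/2}H_jX_j^{-1/2}$ and $A=\sum_jA_j$, where $A_j$ acts on the $j$-th factor. Since $x_n^{p-1}x_m^{-1}=(x_nx_m)^{p/2-1}e^{t_{nm}}$,
\begin{equation}\label{eq:gram}
\tr\Omega AA^*=\Big\langle\xi,\Big(T+\frac{e^t}{w(t)}\Big)\xi\Big\rangle\,,\qquad \tr\Omega A^*A=\Big\langle\xi,\Big(T+\frac{e^{-t}}{w(t)}\Big)\xi\Big\rangle\,.
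\end{equation}
Both are non-negative, and \eqref{eq:system} follows by density.

The system is strict. To see this, let $\xi$ be a finite combination of eigenvectors of $t$ with $\langle\xi,(T+e^t/w(t))\xi\rangle=0$. The eigenvalues of $X_j$ have finite multiplicity, so each column of the matrix $A_j$ has finitely many non-zero entries. We approximate $\xi$ by finite matrices within the same eigenspaces. For each product $e$ of basis vectors, the approximations to $Ae$ converge in a fixed finite dimensional space. Since $\tr\Omega AA^*\geq\|\Omega^{1/2}Ae\|^2$, \eqref{eq:gram} yields $\Omega^{1/2}Ae=0$, and hence $Ae=0$. As this holds for all $e$, each $A_j$ is a multiple of the identity. The constraint in the definition of $\mathfrak K_j$ then forces $\xi=0$.

\emph{Step 3. Rotating two maximizers.} Let $(X_j')$ be a second maximizer, possibly the same one, with system $(\mathfrak K',t',T')$. Put $\mathbf X_j=X_j\otimes X_j'$. On $\mathfrak H_j\otimes\mathfrak H_j$ let
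$$
J_j=\sum_i(\ann_i^*\otimes\ann_i-\ann_i\otimes\ann_i^*)\,.
$$
Conjugation by the unitary $e^{\theta J_j}$ maps $D(z)\otimes D(z')$ to
$$
D(z\cos\theta+z'\sin\theta)\otimes D(z'\cos\theta-z\sin\theta)\,.
$$
Since $C$ is a centered Gaussian, $C\otimes C$ commutes with $\bigotimes_je^{\theta J_j}$. The $\mathbf X_j$ satisfy \eqref{eq:el} with $C\otimes C$ in place of $C$, and therefore so do the operators $e^{\theta J_j}\mathbf X_je^{-\theta J_j}$. By Step 1 we may differentiate at $\theta=0$ in trace norm. We obtain
\begin{equation}\label{eq:linearized}
[J_j,\mathbf X_j^{p_j-1}]=\sum_{l\neq j}\tr_{\neq j}\Big((C\otimes C)\,\Big([J_l,\mathbf X_l]\otimes\bigotimes_{i\neq j,l}\mathbf X_i\Big)\Big)\,.
\end{equation}

Let $\tilde J_j$ arise from $J_j$ by replacing $\ann_i$ with $\ann_i-\tr X_j^{p_j}\ann_i$ in the first factor and with $\ann_i-\tr (X_j')^{p_j}\ann_i$ in the second. Put $\Xi_j=[\tilde J_j,\mathbf X_j]$. This is a finite sum of terms $\pm RX_j\otimes R'X_j'$ and $\pm X_jR\otimes X_j'R'$, where $R,R'$ are shifted creation or annihilation operators. We have $RX_j,X_jR\in\mathfrak K_j$, because of the shift, \eqref{eq:decay} and the bound
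$$
\frac{x^{p-1}-y^{p-1}}{x-y}\,y^2\leq p\,\max\{x,y\}^p\,.
$$
Thus $\Xi_j\in\mathfrak K_j\otimes\mathfrak K_j'$. Truncating $RX_l$ or $X_lR$ and correcting one diagonal entry gives finite matrices which converge both in $\mathfrak K_l$ and in $\mathcal S^1$. So \eqref{eq:defT} remains valid when $\tilde H$ is one of these operators.

We multiply \eqref{eq:linearized} by $(H\otimes H')^*$, with finite matrices $H\in\mathfrak K_j$ and $H'\in\mathfrak K_j'$, and take the trace. The result does not change if each $J_l$ is replaced by $\tilde J_l$. Indeed, $J_l-\tilde J_l$ is a sum of operators acting on one copy only, and the other copy then contributes a factor $\tr X_j^{p_j-1}H^*=0$ or its primed analogue. The right side becomes $\langle H\otimes H',((T\circ T')\Xi)_j\rangle$. On the left side, each matrix element of $[\tilde J_j,\mathbf X_j^{p_j-1}]$ equals the corresponding element of $\Xi_j$ times the divided difference
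$$
\frac{(x_nx'_{n'})^{p-1}-(x_mx'_{m'})^{p-1}}{x_nx'_{n'}-x_mx'_{m'}}=(x_nx_mx'_{n'}x'_{m'})^{p/2-1}\,w_a(t_{nm}+t'_{n'm'})\,.
$$
So the left side is $\langle G(t,t')(H\otimes H'),\Xi_j\rangle$. The test vectors span a core of $G(t,t')$, and we conclude that $(T\circ T')\Xi=G(t,t')\Xi$. By Theorem \ref{mainabstract}, $\Xi=0$.

\emph{Step 4. Conclusion.} The operator $\tilde J_j$ is conjugate to $J_j$ by a product of two Weyl operators. Hence $\Xi_j=0$ means that, after suitable displacements of $X_j$ and $X_j'$, their tensor product commutes with $e^{\theta J_j}$. Let $\chi,\tilde\chi$ be the characteristic functions of the displaced operators, normalized to be $1$ at the origin. They are $C^2$ by \eqref{eq:decay}, and
$$
\chi(z\cos\theta+z'\sin\theta)\,\tilde\chi(z'\cos\theta-z\sin\theta)=\chi(z)\,\tilde\chi(z')\,.
$$
Taking $z=0$ and $\theta=\pi/2$ gives $\chi=\tilde\chi$. Differentiating in $\theta$ at $0$, and then in $z'$ at $0$, gives $\nabla\chi(z)=\chi(z)\,\nabla^2\chi(0)\,z$ on $\R^{2s}$. Thus $\chi$ is a Gaussian.

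We have shown that $X_j$ and $X_j'$ are multiples of Gaussian states and agree up to a displacement. If $Q$ and $l$ are the forms belonging to $\bigotimes X_j$, and $Q_C$ is that of $C$, then by Parseval's identity $\Lambda$ is proportional to $\int e^{il(z)-Q(z)-Q_C(z)}dz$. This is maximal only for $l=0$, and displacements do not change norms. So every maximizer is centered, and $X_j=X_j'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainmulti}]
Let $\mathcal G$ denote the right side. We may assume that $\mathcal G<\infty$, and we have to bound the left side by $\mathcal G$.

\emph{Reduction to positive operators.} The following argument is well known \cite{Au}. By complete positivity,
$$
\begin{pmatrix}\Phi(|X^*|)&\Phi(X)\\ \Phi(X)^*&\Phi(|X|)\end{pmatrix}\geq0\,.
$$
So $\Phi(X)=\Phi(|X^*|)^{1/2}B\,\Phi(|X|)^{1/2}$ with a contraction $B$, and $\|\Phi(X)\|_q^2\leq\|\Phi(|X^*|)\|_q\|\Phi(|X|)\|_q$. By this and duality, with $p_0=q'$, it suffices to show that
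\begin{equation}\label{eq:goal}
\tr X_0\,\Phi(X_1\otimes\cdots\otimes X_k)\leq\mathcal G\prod_{j=0}^k\|X_j\|_{p_j}
\end{equation}
for non-negative trace class $X_j$. The hypotheses say that $1/p_j+1/p_l\geq1$ for all $0\leq j<l\leq k$.

\emph{Regularization.} Let $\Delta=e^{-\epsilon N}$, and let $\Lambda_\epsilon(X)$ be the left side of \eqref{eq:goal} with each $X_j$ replaced by $\Delta X_j\Delta$. Then
$$
\Lambda_\epsilon(X)=\tr C_\epsilon\,(X_0\otimes X_1^T\otimes\cdots\otimes X_k^T)\,,
$$
where
$$
C_\epsilon=(\Delta\otimes1)\,(\Phi\otimes\mathrm{id})\big(|\Theta\rangle\langle\Theta|\big)\,(\Delta\otimes1)\,,\qquad \Theta=\sum_n\Delta|n\rangle\otimes|n\rangle\,,
$$
and $(|n\rangle)$ is the number basis of the input space. The vector $\Theta$ is a multiple of a product of two-mode squeezed vacua, so $C_\epsilon$ is a multiple of a centered Gaussian state. Let $C_{\epsilon,\delta}$ be obtained from it by adding $\delta|z|^2$ to its quadratic form. For $0<\eta<1$ put $1/\tilde p_j=(1-\eta)/p_j+3\eta/4$.

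Proposition \ref{nondeg} applies to $C_{\epsilon,\delta}$ and the exponents $\tilde p_j$. Write the maximizer as $(Z_0,Z_1^T,\ldots,Z_k^T)$. For each symmetry of $\Phi$, the operator $C_{\epsilon,\delta}$ commutes with $U_0\otimes\overline{U_1}\otimes\cdots\otimes\overline{U_k}$. By uniqueness, $Z_j$ commutes with $U_j$. So for $j\geq1$ the operator $\Delta Z_j\Delta$ is a multiple of one of the states admitted in the definition of $\mathcal G$. By H\"older's inequality,
$$
\Lambda_\epsilon(Z)\leq\mathcal G\prod_{j=0}^k\|\Delta Z_j\Delta\|_{p_j}\leq\mathcal G\prod_{j=0}^k\|\Delta^2\|_{r_j}\,,\qquad \frac1{r_j}=\max\Big\{\frac1{p_j}-\frac1{\tilde p_j},0\Big\}\,.
$$
Since $\|\cdot\|_\infty\leq\|\cdot\|_{\tilde p_j}$, it follows that for all non-negative trace class $X_j$
$$
\Lambda_\epsilon(X)\leq\Big(\mathcal G\prod_j\|\Delta^2\|_{r_j}+2\|C_\epsilon-C_{\epsilon,\delta}\|_1\Big)\prod_j\|X_j\|_{\tilde p_j}\,.
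$$
We let $\delta\to0$, then $\eta\to0$, so that $\|\Delta^2\|_{r_j}\to\|\Delta^2\|_\infty=1$, and finally $\epsilon\to0$. This proves \eqref{eq:goal}.
\end{proof}

\begin{remark}
The uniqueness statement in Proposition \ref{nondeg} does not carry over to all channels. For the identity channel and $p<q$, every pure state is a maximizer. We do not know whether the condition $1/p_j+1/p_l\geq1$ in Theorem \ref{mainmulti} can be removed. It is void for a single input, and for the beam splitter it holds whenever the constant is finite.
\end{remark}

Finally, we determine when the norm in Theorem \ref{maingauss} is finite. For $p=1$ it always is. For gauge-covariant channels with $s=s'$ and $q\leq p<\infty$, the following is contained in \cite{FrLi}.

\begin{proposition}\label{bounded}
Let $\Phi$ be a Gaussian channel, $1<p\leq\infty$ and $1\leq q\leq\infty$. If $p\leq q$ and $K$ is surjective, then $\|\Phi\|_{\mathcal S^p\to\mathcal S^q}<\infty$. Otherwise $\|\Phi(\omega)\|_q/\|\omega\|_p$ is unbounded on Gaussian states.
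\end{proposition}

\begin{proof}
If $\omega$ has the quadratic form $Q$, then $\Phi(\omega)$ has the form $\tilde Q=K^TQK+\mu$. By \eqref{eq:thermal}, the quotient $\|\Phi(\omega)\|_q/\|\omega\|_p$ is bounded above and below by constant multiples of
$$
(\det Q)^{1/(2p')}\,(\det\tilde Q)^{-1/(2q')}\,.
$$
If $q<p$, take $Q=(E+\frac12)|z|^2$ with $E\to\infty$. Then $\det Q\sim E^{2s}$ and $\det\tilde Q=O(E^{2s})$, so the quotient diverges. If $K$ is not surjective, add to $Q$ a large multiple of the projection onto the orthogonal complement of the range of $K$. This makes $\det Q$ large and leaves $\tilde Q$ unchanged.

Now let $K$ be surjective and $p\leq q$. The form $\tilde Q$ is positive definite and equals $\mu$ on $\ker K$. Taking the Schur complement with respect to $\ker K$ and using $\mu\geq0$ gives $\det\tilde Q\geq c\det Q$ with $c>0$ independent of $Q$. Since $\det Q\geq4^{-s}$, the quotient is bounded, and Theorem \ref{mainmulti} completes the proof.
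\end{proof}


\end{document}
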